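\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ms}[1]{\mathsf{#1}}
\newcommand{\ii}{\mathrm i}
\newcommand{\be}{\bar\eta}
\newcommand{\dm}{\diamond}
\newcommand{\ep}{\epsilon}
\newcommand{\dd}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Burgers equations at arbitrary asymmetry]{Viscous Burgers equations from exclusion processes with arbitrary asymmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider gradient exclusion processes with a drift of strength $\gamma_n$, $1/n\ll\gamma_n=O(1)$, started from a small perturbation of a constant density. In every dimension $d\ge2$ and for every such strength, we derive a viscous Burgers equation for the perturbation and identify the viscosity. In dimension two the viscosity is enhanced by a factor $(1+C\gamma_n^2\log n)^{2/3}$. In particular, we obtain the incompressible limit of the two-dimensional asymmetric exclusion process, with a drift in any direction.
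\end{abstract}

\maketitle

\section{Introduction}

The viscosity of a fluid is invisible on the Euler scale. One way to extract it from a microscopic model is to follow a small perturbation of an equilibrium state for a long time. This is the incompressible limit. For exclusion processes with a drift of order one it is known in dimension $d\ge3$. The main subject of this article is dimension two, where the transport coefficients diverge.

Consider an exclusion process on the torus $\T^d_n=(\Z/n\Z)^d$ with diffusivity $D$ and mobility $\sigma$, driven by a field $\gamma\,\mb m$. Suppose that the density is $\alpha+\ep\,v(x/n)$. In the frame which moves with the characteristic velocity, diffusion and nonlinear transport balance at times of order $n^2$ if $\ep=1/(\gamma n)$. One then expects that
\begin{equation}\label{beq}
\partial_tv\;=\;\nabla\cdot\mb A\nabla v\;-\;\mb b\cdot\nabla(v^2)\,,\qquad \mb b=\tfrac12\sigma''(\alpha)\,\mb m\,,
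\end{equation}
for some viscosity matrix $\mb A$.

Esposito, Marra and Yau \cite{emy} proved this for the simple exclusion process with $\gamma$ fixed and $d\ge3$. Jara, Landim and Tsunoda \cite{jlt} treated gradient speed-change models in all dimensions. Let $g_d(n)$ be $n$, $\log n$ or $1$ according to whether $d=1$, $d=2$ or $d\ge3$. They derived \eqref{beq}, with $\mb A=D(\alpha)$, when $\sigma'(\alpha)=0$ and
\begin{equation}\label{window}
n^2\ep^4\le C\,g_d(n)\,,\qquad \gamma^2g_d(n)\to0\,.
\end{equation}
Their proof bounds a relative entropy by $Cn^{d-2}g_d(n)$. The second condition says that this is smaller than $n^d\ep^2$, the entropy of the perturbation itself. In \cite[Remark 2.5]{jlt} they note that in dimension two this condition misses the scale of the fluctuations by a factor $\sqrt{\log n}$, and they suggest that non-gradient corrections are needed to reach $\ep=1/n$ when $d\ge3$.

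We remove both conditions in \eqref{window} for $d\ge2$, at any density $\alpha$, provided that $\mb b\neq0$ if $d=2$. The second one turns out to be the exact condition for the viscosity to be $D(\alpha)$ when $\mb b\ne0$. Beyond it, in dimension two, the density fluctuations of wavelength at most $r$ add a term $\beta(r)\,\mb b\otimes\mb b$ to the viscosity, where
\begin{equation}\label{ode}
\frac{d\beta}{d\log r}\;=\;\frac{\gamma^2\alpha(1-\alpha)}{2\pi\sqrt{\det(D^1+\beta\,\mb b\otimes\mb b)}}
\end{equation}
and $D^1$ is a microscopic diffusion matrix. The resulting enhancement is $\kappa=(1+C\gamma^2\log n)^{2/3}$. Theorem \ref{main} shows that perturbations of size $\kappa/(\gamma n)$ follow \eqref{beq} on the time scale $n^2/\kappa$. For $\gamma$ fixed, these scales are $(\log n)^{2/3}/n$ and $n^2/(\log n)^{2/3}$.

The proof uses Yau's relative entropy method \cite{y91} with a corrector, as in \cite{emy}, and the flow technique of Jara and Menezes \cite{jm}. The corrector has two parts. The local part solves a fluctuation-dissipation equation. For simple exclusion in $d\ge3$ this equation was solved by Landim and Yau \cite{ly}; see also \cite{lov}. We solve it for speed-change models, and also in dimension two for functions whose expectation has no quadratic term in the density. The argument is a variant of the graded sector condition \cite{svy,htv}, in which sets are graded both by their cardinality and by the logarithm of their diameter. The second part is needed only in dimension two. It is a polynomial of slowly growing degree which involves all length scales and implements \eqref{ode}.

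The exponent $2/3$ was predicted by van Beijeren, Kutner and Spohn \cite{bks} and established, up to subleading factors, by Yau \cite{y04}. Quastel and Valk\'o \cite{qv} bounded the diffusivity of speed-change models. For the stochastic Burgers equation, equation \eqref{ode} and Gaussian limits were obtained by Cannizzaro, Gubinelli and Toninelli \cite{cgt} at weak coupling and by Cannizzaro, Moulard and Toninelli \cite{cmt} at strong coupling; see also \cite{ckm}. The idea of building an approximate resolvent from a scale-dependent diffusivity comes from these papers. The product form that we give to it is inspired by the scale-by-scale homogenization of \cite{cmow,mow}.

The closest work is that of Moulard \cite{m}. Using an approximate fluctuation-dissipation relation, he proves the sharp $(\log t)^{2/3}$ law and a Gaussian limit for the stationary fluctuations of the two-dimensional simple exclusion process, when the asymmetric part of the jump kernel is supported on a line. The perturbations considered here are much larger than those fluctuations, and their limit equation is nonlinear. We also allow speed change and an oblique drift. Other results on perturbations of equilibrium can be found in \cite{mtx,xz}.

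\section{Notation and results}

\subsection{Model}
Let $\Omega_n=\{0,1\}^{\T^d_n}$ and denote the translations by $\tau_x$. For an edge $e=(e^-,e^+)=(x,x+e_j)$, let $\sigma^e$ exchange $\eta_{e^-}$ and $\eta_{e^+}$, and put $\nabla_ef=f\circ\sigma^e-f$.

Fix strictly positive cylinder functions $c_1,\dots,c_d$ such that $c_j$ does not depend on $\eta_0$, $\eta_{e_j}$. We assume the gradient condition: $c_j(\eta)(\eta_0-\eta_{e_j})$ is a finite sum of differences $\tau_zf-f$ of cylinder functions. Fix $\mb m\in\mathbb R^d$ and $\gamma_0>0$ with $1+\gamma_0m_j\ge0$ for all $j$. For $0\le\gamma\le\gamma_0$, let
\[
L=\sum_er_e\nabla_e\,,\qquad r_{(x,x+e_j)}=(\tau_xc_j)\,\{1+\gamma\,m_j\,\eta_x(1-\eta_{x+e_j})\}\,.
\]
This is the model of \cite{jlt}, where $a_n=n\gamma$. Put $r^*_e=r_e\circ\sigma^e$. The gradient condition gives $\sum_er_e=\sum_er_e^*$. Hence all Bernoulli measures $\nu_\alpha$ are invariant, and the adjoint of $L$ is $L^*=\sum_er^*_e\nabla_e$.

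Fix $\alpha\in(0,1)$ and write $\nu=\nu_\alpha$, $\chi=\alpha(1-\alpha)$, $\be_x=\eta_x-\alpha$ and $\be_A=\prod_{x\in A}\be_x$. The monomial $\be_A$ has degree $|A|$. Let $(f)_1$ and $(f)_{\ge2}$ be the parts of $f$ of degree one and of degree at least two. Let $\mf m_k(f)$ be the sum of the coefficients of degree $k$, so that $E_{\nu_{\alpha+t}}[f]=\sum_k\mf m_k(f)t^k$. Denote by $\mc C$ the space of cylinder functions with $f=(f)_{\ge2}$. A finite sum of differences $\tau_zf-f$ with $f\in\mc C$ is called \emph{null}.

The mobility is the diagonal matrix with entries $\sigma_{jj}(a)=a(1-a)E_{\nu_a}[c_j]$. Set
\[
\mb q=\sigma'(\alpha)\mb m\,,\qquad \mb b=\tfrac12\sigma''(\alpha)\mb m\,,\qquad w_j=\big(\tfrac12m_jc_j(\eta_0-\eta_{e_j})^2\big)_{\ge2}\,,
\]
and $w=(w_1,\dots,w_d)$. Note that $\mf m_2(w_j)=b_j$.

\subsection{The viscosity}
For mean-zero cylinder functions let $\dd{f,g}=\sum_xE_\nu[f\,\tau_xg]$ and
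\[
\|f\|_{-1}=\sup\{\dd{f,g}:g\in\mc C,\ \dd{g,-Lg}\le1\}\,.
\]
We call $h\in\mc C$ \emph{admissible} if $d\ge3$, or if $d=2$ and $\mf m_2(h)=0$. The next result defines the Green-Kubo coefficient of such a function.

\begin{proposition}\label{fdt}
Let $0\le\gamma\le\gamma_0$ and let $h$ be admissible. There exist $u_l\in\mc C$ such that $\|h+L^*u_l\|_{-1}\to0$. The limit $\mf d(h)=\lim_l\dd{u_l,h}$ exists, does not depend on the sequence, and is a quadratic form in $h$. It is strictly positive unless $h$ is null.
\end{proposition}

From now on $\gamma=\gamma_n\in(0,\gamma_0]$ and $n\gamma_n\to\infty$. We assume that the limits
\[
\gamma_\infty=\lim_n\gamma_n\,,\qquad \lambda=\lim_n\gamma_n^2\,g_d(n)\in[0,\infty]
\]
exist, which is always true along a subsequence. The form $\mf d$ is computed at $\gamma_\infty$. Let $D^0_n$ be the diagonal matrix with entries $(1+\gamma_nm_j/2)E_\nu[c_j]$, and let $D^0$ be its limit. If $\gamma_\infty=0$, then $D^0$ is the diffusivity $D(\alpha)$ of \cite{jlt}. We define $\kappa_n$ and $\mb A$ in three regimes.

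\smallskip
\noindent\textbf{(I)} If $d\ge1$ and $\lambda=0$, let $\kappa_n=1$ and $\mb A=D^0$.

\smallskip
\noindent\textbf{(II)} If $d\ge3$ and $\lambda>0$, let $\kappa_n=1$ and let $\mb A$ be the symmetric matrix given by
\[
\mb k\cdot\mb A\mb k=\mb k\cdot D^0\mb k+\gamma_\infty^2\chi^{-1}\,\mf d(\mb k\cdot w)\,.
\]

\noindent\textbf{(III)} If $d=2$, $\lambda>0$ and $\mb b\neq0$, let $\mb n$ be a unit vector orthogonal to $\mb b$. Then $\mb n\cdot w$ is admissible. Let
\begin{gather*}
D^1=D^0+\gamma_\infty^2\chi^{-1}\,\mf d(\mb n\cdot w)\;\mb n\otimes\mb n\,,\qquad \mf b=\mb b\cdot(D^1)^{-1}\mb b\,,\\
\kappa_n=\Big(1+\frac{3\chi\mf b\,\gamma_n^2\log n}{4\pi\sqrt{\det D^1}}\Big)^{2/3},\qquad
\mb A=\lim_n\frac1{\kappa_n}\Big(D^1+\frac{\kappa_n-1}{\mf b}\,\mb b\otimes\mb b\Big)\,.
\end{gather*}

In all cases the time scale and the size of the perturbation are
\[
T_n=n^2/\kappa_n\,,\qquad \ep_n=\kappa_n/(n\gamma_n)\,.
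\]

\subsection{Main results}
Denote the relative entropy by $H(\cdot\,|\,\cdot)$.

\begin{theorem}\label{main}
Consider any of the regimes (I), (II), (III). Let $v\in C^{1,2}([0,t_0]\times\T^d)$ solve \eqref{beq}, and let $\nu^n_t$ be the product measure on $\Omega_n$ with densities
\[
\varrho^n_t(x)=\alpha+\ep_n\,v\big(t,\,x/n-t\mb q/\ep_n\big)\,.
\]
Let $\mu^n_t$ be the law at time $t$ of the process with generator $T_nL$. If $H(\mu^n_0|\nu^n_0)=o(n^d\ep_n^2)$, then
\[
\sup_{0\le t\le t_0}H(\mu^n_t\,|\,\nu^n_t)=o(n^d\ep_n^2)\,.
\]
\end{theorem}

\begin{corollary}\label{cor}
Under the same assumptions, for every $t\le t_0$, bounded function $G$ on $\T^d$ and cylinder function $\Psi$,
\[
\lim_{n\to\infty}\frac1{n^d\ep_n}\,E_{\mu^n_t}\Big|\sum_xG\big(x/n-t\mb q/\ep_n\big)\big\{\tau_x\Psi-E_{\nu_{\varrho^n_t(x)}}[\Psi]\big\}\Big|=0\,.
\]
\end{corollary}

\begin{remark}
Let $d=2$, $\mb b\ne0$ and $0<\lambda<\infty$. Then $\kappa_n\to\kappa_\infty\in(1,\infty)$. In the normalization of \cite{jlt}, with time scale $n^2$ and amplitude $1/a_n$, the viscosity is $D(\alpha)+(\kappa_\infty-1)\,\mb b\otimes\mb b/\mf b$. The conclusion of \cite[Corollary 2.3]{jlt} therefore fails when $\ep_n$ is of order $\sqrt{\log n}/n$, and the logarithm in its hypothesis cannot be removed.
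\end{remark}

\begin{remark}
If $d=2$ and $\lambda=\infty$, then $\mb A$ has rank one, and
\[
\kappa_n\mb A\;\sim\;\Big(\frac{3\chi\gamma_n^2\log n}{4\pi}\Big)^{2/3}\frac{\mb b\otimes\mb b}{(|\mb b|^2\;\mb n\cdot D^1\mb n)^{1/3}}\,.
\]
For simple exclusion with $\mb m$ parallel to an axis, $\mb n\cdot w=0$, and this is half the diffusivity at time $n^2$ computed in \cite{m}, as it should be. If $m_1m_2\ne0$, then $\mb n\cdot w$ is a non-zero multiple of $\be_0\be_{e_1}-\be_0\be_{e_2}$. For fixed $\gamma$ the constant is then strictly smaller than the one given by $D^0$.
\end{remark}

\begin{remark}
In dimension one $\lambda=0$ is necessary for a law of large numbers at amplitude $1/a_n$, since otherwise the fluctuations are at least as large as the perturbation. We do not treat $d=2$, $\lambda>0$, $\mb b=0$, where \eqref{beq} is linear. Regime (I) is the easy part of the theorem. We obtain no rate of convergence, so inside the window \eqref{window} the entropy bound of \cite{jlt} remains more precise.
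\end{remark}

\begin{remark}
Smooth initial data have global smooth solutions in all regimes. Indeed, $\mb A\ge c\,\mb b\otimes\mb b$. After adding a small multiple of the Laplacian, the maximum principle bounds $\|v\|_\infty$, and integration by parts gives $\frac d{dt}\|v\|^2_{H^s}\le C\|v^2\|_{H^s}^2\le C\|v\|_\infty^2\|v\|_{H^s}^2$, uniformly in the added term.
\end{remark}

Sections \ref{s3} and \ref{s4} reduce the results to the existence of correctors, stated in Proposition \ref{corr}. Section \ref{s5} constructs them in regimes (I) and (II), using the fluctuation-dissipation equation solved in Section \ref{s6}. Section \ref{s7} computes the adjoint generator on polynomials, and Section \ref{s8} treats regime (III).

\section{Entropy production}\label{s3}

We omit the index $n$ and set
\[
N=n^d\ep^2\,,\qquad \Theta=\kappa/\gamma^2=T\ep^2\,.
\]
In all regimes $\ep\to0$, $n\ep\ge c$ and $N\to\infty$. We write $\|\cdot\|_p$ for the norm of $L^p(\nu)$, $\langle\cdot,\cdot\rangle$ for the Hermitian product of $L^2(\nu)$, and $\|\cdot\|$ for $\ell^2$ norms. Let
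\[
\Gamma(F,F')=\tfrac12\sum_er^*_e\,\nabla_eF\,\nabla_eF'\,,\qquad \mc E(F)=\sum_e\|\nabla_eF\|_2^2\,.
\]
Then $E_\nu\Gamma(F,\bar F)=-\mathrm{Re}\langle L^*F,F\rangle$ is comparable to $\mc E(F)$.

\subsection{Two estimates along the dynamics}

\begin{lemma}\label{ent}
If $F_t:\Omega_n\to\mathbb R$ is continuously differentiable in time, then
\[
\Big[H(\mu_s|\nu)-E_{\mu_s}F_s\Big]_{0}^{t}\le\int_0^tE_{\mu_s}\Big[(TL^*-\partial_s)F_s+T\,\Gamma(F_s,F_s)+CT\sum_e|\nabla_eF_s|^3\Big]ds\,.
\]
\end{lemma}

\begin{proof}
By continuity we may assume that $g=d\mu_s/d\nu$ is positive. The derivative of the entropy is $T\sum_eE_\nu[r_e\,g\,\nabla_e\log g]$. Let $\varphi_e=\nabla_eF\;\mb 1\{|\nabla_eF|\le1\}$, which changes sign under $\sigma^e$. Apply $\log z\le\varphi_e+ze^{-\varphi_e}-1$ with $z=g\circ\sigma^e/g$, change variables, and use $\sum r_e=\sum r^*_e$. The derivative is at most
\[
T\,E_{\mu_s}\sum_e\big\{r_e\varphi_e+r^*_e(e^{\varphi_e}-1)\big\}\,.
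\]
Subtract $\frac d{ds}E_{\mu_s}F_s=E_{\mu_s}[\partial_sF+T\sum_er_e\nabla_eF]$ and expand the exponential.
\end{proof}

Remainders will be measured in the seminorms
\begin{gather*}
\|S\|_\circ=N^{-1/2}\|S\|_2+N^{-1}\|S\|_N\,,\\
|R|_*=\inf\Big\{(n^d\Theta)^{-1/2}\Big\|\sum_e|\theta_e|^2\Big\|_N^{1/2}+\|S\|_\circ\Big\}\,.
\end{gather*}
The infimum is over all decompositions $R=\sum_e\theta_e+S$ with $\theta_e\circ\sigma^e=-\theta_e$. Note that $n^d\Theta=NT$. We write $R\approx R'$ if $|R-R'|_*\to0$.

\begin{lemma}\label{apriori}
Assume that $\|d\mu_0/d\nu\|_2\le e^{C_0N}$. Then, for all functions $S$ and $R$,
\[
E_{\mu_t}|S|\le C\|S\|_N\,,\qquad \int_0^{t_0}|E_{\mu_t}R|\,dt\le CN\,|R|_*\,.
\]
\end{lemma}

\begin{proof}
Let $g_t=d\mu_t/d\nu$. Its $L^2$ norm decreases, so $\|g_t\|_{N/(N-1)}\le\|g_t\|_2^{2/N}\le e^{2C_0}$. The first bound is now H\"older's inequality. Since $H(\mu_0|\nu)\le2C_0N$, the usual entropy estimate \cite[Section 5.2]{kl} gives $T\int_0^{t_0}\mc E(\sqrt{g_t})\,dt\le CN$. Finally, $E_{\mu_t}\theta_e=-\frac12E_\nu[\theta_e\nabla_eg_t]$, so
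\[
\Big|E_{\mu_t}\sum_e\theta_e\Big|^2\le\mc E(\sqrt{g_t})\;E_{\mu_t}\sum_e|\theta_e|^2\,.\qedhere
\]
\end{proof}

\subsection{Block averages}
We use three standard moment bounds, for $p\ge2$. If the $\zeta_x$ are independent, centered and bounded by $1$, and $M$ is a matrix, then
\begin{equation}\label{c1}
\big\|\,\|M\zeta\|\,\big\|_p\le C\big(\|M\|_{\rm HS}+\sqrt p\,\|M\|_{\rm op}\big)\,.
\end{equation}
This follows from symmetrization, the contraction principle and Gaussian concentration \cite{lt}. It extends to $\zeta_x=\tau_x\be_A$, $A\neq\emptyset$, with a constant depending only on $|A|$, since these variables split into $|A|^2$ families of independent ones. If the $\zeta_x$ are centered and depend only on the sites within distance $r\ge1$ of $x$, a similar splitting and the Marcinkiewicz-Zygmund inequality give
\begin{equation}\label{c2}
\Big\|\sum_x\zeta_x\Big\|_p\le C\,(p\,n^dr^d)^{1/2}\max_x\|\zeta_x\|_p\,.
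\end{equation}
If $f$ has degree at most $k$, hypercontractivity \cite[Chapter 10]{od} gives
\begin{equation}\label{c3}
\|f\|_p\le(Cp)^{k/2}\|f\|_2\,.
\end{equation}

A flow is a function $\phi$ on edges. Its divergence is defined by $\sum_z\dv\phi(z)\,\be_z=\sum_e\phi(e)(\eta_{e^-}-\eta_{e^+})$. As in \cite{lp10}, consider the path in $\Z_+^d$ which starts at $0$ and jumps from $z$ to $z+e_j$ with probability $(z_j+1)/(|z|_1+d)$. At time $r$ it is uniform on $\{z\in\Z^d_+:|z|_1=r\}$. Let $\pi_s$ be its law at an independent time, uniform in $\{s-1,\dots,2s-2\}$. Then
\begin{equation}\label{pi}
\pi_1=\delta_0\,,\qquad \pi_s\le Cs^{-d}\,,\qquad \|\pi_s(\cdot+z)-\pi_s\|^2\le C|z|s^{-d-1}\,.
\end{equation}
For $s\le s'$, let $\phi_{s,s'}(e)$ be the probability that the path stopped as for $\pi_{s'}$ uses $e$, minus the same probability for $\pi_s$. This flow is supported in $\Z^d_+$, and
\begin{equation}\label{phi}
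\dv\phi_{s,s'}=\pi_s-\pi_{s'}\,,\qquad \|\phi_{s,s'}\|^2\le C\sum_{r=s}^{2s'}r^{1-d}\,,\qquad \sum_e|\phi_{s,s'}(e)|\le2s'\,.
\end{equation}

Choose integers $\ell=\ell_n$ such that
\begin{equation}\label{ell}
\ell^2=o(T)\,,\qquad (n/\ell)^d=o(N)\,,\qquad n/\ell=\ep^{-o(1)}\,.
\end{equation}
It suffices that $\ell/\sqrt T\to0$ slowly. In regime (III) this is because $N=\kappa\Theta$, $\Theta\to\infty$ and $\ep=n^{-1+o(1)}$. Define
\[
\be^\pm=\sum_z\pi_\ell(z)\,\be_{\pm z}\,,\qquad Q=\be^+\be^-\,.
\]

For $p\in(2\pi/n)\Z^d$ write
\[
[f]_p=\sum_xe^{\ii p\cdot x}\tau_xf\,,\qquad \ms e_p=[\be_0]_p\,.
\]
When $\mb k\in2\pi\Z^d$ is fixed, we put $P=\mb k/n$, $[f]=[f]_P$ and $\mc L=L^*+\ii\gamma\,\mb q\cdot P$. By \eqref{c1}, \eqref{c2} and \eqref{ell},
\begin{equation}\label{static}
\|\ep\,\ms e_P\|_\circ\le C\,,\qquad \Big\|\sum_x(\tau_x\be^\pm)^2\Big\|_N\le CN\,,\qquad \|[Q]\|_2=o(\sqrt N)\,.
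\end{equation}

\subsection{The correctors}

\begin{proposition}\label{corr}
Let $\mc K\subset2\pi\Z^d$ be finite and symmetric. There exist functions $F_{\mb k}$, $\mb k\in\mc K$, of the form $[f]_P$ with $f$ depending on $n$ and $\mb k$, such that $F_{-\mb k}=\bar F_{\mb k}$ and, for all $\mb k,\mb k'\in\mc K$,
\begin{itemize}
\item[(a)] $\|F_{\mb k}-\ep\,\ms e_P\|_\circ\to0$;
\item[(b)] $T\mc LF_{\mb k}\approx-(\mb k\cdot\mb A\mb k)\,\ep\,\ms e_P-\ii(\mb b\cdot\mb k)[Q]$;
\item[(c)] $\big\|\Gamma(F_{\mb k},F_{\mb k'})-E_\nu\Gamma(F_{\mb k},F_{\mb k'})\big\|_N+\big\|\sum_e|\nabla_eF_{\mb k}|^3\big\|_N=o(N/T)$.
\end{itemize}
\end{proposition}

By a diagonal argument, it is enough to find for each $\delta>0$ functions which satisfy (a), (c), and (b) with an error at most $C\delta+o(1)$ in $|\cdot|_*$. The expectations in (c) are determined by (a) and (b).

\begin{lemma}\label{mean}
We have $(T/N)\,E_\nu\Gamma(F_{\mb k},F_{\mb k'})\to\chi\,(\mb k\cdot\mb A\mb k)\,\mb 1\{\mb k'=-\mb k\}$.
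\end{lemma}

\begin{proof}
If $\mb k'\ne-\mb k$, the expectation vanishes by translation invariance. Otherwise the left-hand side equals $y=-N^{-1}\mathrm{Re}\langle T\mc LF_{\mb k},F_{\mb k}\rangle$. Since $\langle\theta_e,F\rangle=-\frac12\langle\theta_e,\nabla_eF\rangle$ and $\|F_{\mb k}\|_2\le C\sqrt N$, we have $|\langle R,F_{\mb k}\rangle|\le CN|R|_*(1+\sqrt y)$ for every $R$. Thus (a), (b) and \eqref{static} give $y=\chi\,\mb k\cdot\mb A\mb k+o(1)(1+\sqrt y)$.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{s4}

\begin{proof}[Proof of Theorem \ref{main}]
We first reduce to the setting of Lemma \ref{apriori}. Let $E=\{d\mu_0/d\nu_0>e^N\}$. Then $a=\mu_0(E)\le(H(\mu_0|\nu_0)+1)/N\to0$. Let $\mu'$, $\mu''$ be $\mu_0$ conditioned on $E^c$, $E$. We have
\[
(1-a)H(\mu'|\nu_0)+aH(\mu''|\nu_0)\le H(\mu_0|\nu_0)+\log2=o(N)\,.
\]
The densities of $\nu$ and $\nu_t$ with respect to each other have second moments at most $e^{CN}$. By the entropy inequality, each of $H(\cdot|\nu)$ and $H(\cdot|\nu_t)$ is at most twice the other plus $CN$. As $H(\cdot|\nu)$ decreases in time, $aH(\mu''_t|\nu_t)\le4aH(\mu''|\nu_0)+CaN=o(N)$. By convexity we may replace $\mu_0$ by $\mu'$, which satisfies the hypothesis of Lemma \ref{apriori}.

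Write $x_t=x/n-t\mb q/\ep$ and
\[
\mc Y_t(\varphi)=\frac1{n^d\ep}\sum_x\varphi(x_t)E_{\mu_t}[\be_x]\,,\qquad \mc Q_t(\varphi)=\frac1N\sum_x\varphi(x_t)E_{\mu_t}[\tau_xQ]\,.
\]
Both are bounded by $C\|\varphi\|_\infty$, by Lemma \ref{apriori}, \eqref{c1} and \eqref{static}. A Taylor expansion of $\log d\nu_t/d\nu$ gives
\[
h(t):=\frac\chi NH(\mu_t|\nu_t)=\frac\chi NH(\mu_t|\nu)-\mc Y_t(v_t)+\frac12\int v_t^2+o(1)\,.
\]
Here and below the errors are uniform in $t\le t_0$.

Let $G_t(\theta)=\sum_{\mb k\in\mc K}\hat G_{\mb k}(t)e^{\ii\mb k\cdot\theta}$ be a Fej\'er mean of $v_t$. Apply Lemma \ref{ent} to
\[
F_t=\chi^{-1}\sum_{\mb k\in\mc K}\hat G_{\mb k}(t)\,e^{-\ii t\,\mb k\cdot\mb q/\ep}\,F_{\mb k}\,.
\]
Since $\mb k\cdot\mb q/\ep=T\gamma\,\mb q\cdot P$, the derivative of the phase turns $L^*$ into $\mc L$. Proposition \ref{corr} and Lemmata \ref{apriori} and \ref{mean} yield
\begin{multline*}
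\Big[\frac\chi NH(\mu_s|\nu)-\mc Y_s(G_s)\Big]_0^t\\ \le\int_0^t\Big\{\mc Y_s(\nabla\cdot\mb A\nabla G-\partial_sG)-\mc Q_s(\mb b\cdot\nabla G)+\int\nabla G\cdot\mb A\nabla G\Big\}ds+o(1)\,.
\end{multline*}
The Fej\'er means converge to $v$ in $C^{1,2}$, so this also holds with $v$ in place of $G$. By \eqref{beq}, $\nabla\cdot\mb A\nabla v-\partial_sv=2v\,\mb b\cdot\nabla v$ and $\frac d{ds}\frac12\int v^2=-\int\nabla v\cdot\mb A\nabla v$. Therefore
\[
h(t)\le h(0)+\int_0^t\big\{2\mc Y_s(v\,\mb b\cdot\nabla v)-\mc Q_s(\mb b\cdot\nabla v)\big\}ds+o(1)\,.
\]
Since $\int v^2\,\mb b\cdot\nabla v=0$ and $\ell/n\to0$, the integrand equals
\[
-\frac1NE_{\mu_s}\sum_x(\mb b\cdot\nabla v)(s,x_s)\,\{\tau_x\be^+-\ep v(s,x_s)\}\{\tau_x\be^--\ep v(s,x_s)\}+o(1)\,.
\]
This is at most $CN^{-1}E_{\mu_s}[W^++W^-]+o(1)$, where $W^\pm=\sum_x(\tau_x\be^\pm-E_{\nu_s}\tau_x\be^\pm)^2$. By \eqref{c1}, the $L^p(\nu_s)$ norm of $W^\pm$ is at most $C\{(n/\ell)^d+p\}$ for all $p$. Hence $\log E_{\nu_s}e^{cW^\pm}\le C(n/\ell)^d=o(N)$ for some $c>0$. The entropy inequality now gives $h(t)\le h(0)+C\int_0^th(s)\,ds+o(1)$, and Gronwall's lemma applies.
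\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $S=\sum_xG(x_t)\{\tau_x\Psi-E_{\nu_t}\tau_x\Psi\}$. Hoeffding's and H\"older's inequalities give $\log E_{\nu_t}e^{a|S|}\le\log2+Ca^2n^d$ for all $a>0$. By the entropy inequality and Theorem \ref{main}, $E_{\mu_t}|S|\le C\{n^d(H(\mu_t|\nu_t)+1)\}^{1/2}=o(n^d\ep)$. Finally, $E_{\nu_t}\tau_x\Psi=E_{\nu_{\varrho_t(x)}}\Psi+O(\ep/n)$.
\end{proof}

\section{Local correctors}\label{s5}

Let $A\subset\Z^d$ be finite with $|A|\ge2$. Let $y$ and $y'$ be its largest and smallest points in the lexicographic order, and $A^\circ=A\setminus\{y,y'\}$. Define
\[
\be_A^{s,s'}=\be_{A^\circ}\,\Big(\sum_z\pi_s(z)\be_{y+z}\Big)\Big(\sum_z\pi_{s'}(z)\be_{y'-z}\Big)\,.
\]
The three factors depend on disjoint sets of sites, and $\be_A^{1,1}=\be_A$. The next lemma is a version of \cite[Lemma 3.1]{jm}.

\begin{lemma}\label{repl}
Fix $A$ and $s'$, and let $s=s_n\le\ell$. With a constant $C$ depending only on $|A|$,
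\[
\big|[\be_A^{s,s'}]-\mb 1\{|A|=2\}[Q]\big|_*\le C\Big(\frac1\Theta\sum_{r=s}^{2\ell}r^{1-d}\Big)^{1/2}+o(1)\,.
\]
\end{lemma}

\begin{proof}
By convexity we may take $s'=1$. We have $[\be_A^{s,1}-\be_A^{\ell,1}]=\sum_e\theta_e$, where
\[
\theta_e=(\eta_{e^-}-\eta_{e^+})\sum_xe^{\ii P\cdot x}\phi_{s,\ell}(e-x-y)\,\tau_x\be_{A\setminus\{y\}}\,.
\]
The sum does not depend on the sites of $e$, so $\theta_e\circ\sigma^e=-\theta_e$. By \eqref{c1} and \eqref{phi}, $\|\sum|\theta_e|^2\|_N\le C(n^d\|\phi_{s,\ell}\|^2+N\ell^2)$, and $N\ell^2=o(n^d\Theta)$. In the same way $[\be_A^{\ell,1}-\be_A^{\ell,\ell}]=\sum\theta'_e$. Young's inequality gives $\sum|\theta'_e|^2\le C\ell^2\sum_x(\tau_x\be^+)^2$, so this term is $o(1)$ by \eqref{static}.

It remains to treat $[\be_A^{\ell,\ell}]$. Let $r=\lceil n\ep^{1/d}\rceil$ and $2\le p\le N$. By \eqref{c1}, \eqref{pi} and H\"older's inequality, translating the two averages by $O(r)$ changes $[\be_A^{\ell,\ell}]$ by at most $Cp(n/\ell)^d(r/\ell)^{1/2}=o(p)$ in $L^p$. This settles the case $|A|=2$. If $|A|\ge3$, we may thus replace $[\be_A^{\ell,\ell}]$ by the average of $[\be_{A^\circ}\tau_{-z}Q]=e^{\ii P\cdot z}[Q\,\tau_z\be_{A^\circ}]$ over $z$ in a cube of side $r$. Its $L^p$ norm is at most $Cp(n/\ell)^d(N/r^d)^{1/2}=o(p)$, by \eqref{ell}.
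\end{proof}

In particular, for every $f\in\mc C$,
\begin{equation}\label{crude}
\big|[f]-\mf m_2(f)[Q]\big|_*\le C_f\,(g_d(n)/\Theta)^{1/2}+o(1)\,,\qquad \ep\,[f]\approx0\,.
\end{equation}
The second assertion holds because $\ep^2g_d(n)/\Theta=g_d(n)/T\to0$. It implies that $[f]\approx0$ for null $f$.

The currents of $L$ and $L^*$ across $(0,e_j)$ are, respectively,
\[
W^\pm_j=(1+\gamma m_j/2)\,c_j(\eta_0-\eta_{e_j})\pm\tfrac12\gamma m_j\,c_j(\eta_0-\eta_{e_j})^2\,.
\]
Thus $L^*\ms e_p=\sum_j(e^{\ii p_j}-1)[W_j^-]_p$. By the gradient condition,
\begin{equation}\label{one}
\begin{gathered}
L^*\ms e_p=-\omega(p)\,\ms e_p+\big[-\ii\gamma\,p\cdot w+O(|p|^2)\big]_p\,,\\
\omega(p)=\ii\gamma\,\mb q\cdot p+p\cdot D^0_np+O(|p|^3)\,.
\end{gathered}
\end{equation}
The first error lies in a fixed finite-dimensional subspace of $\mc C$. For the second formula, note that $\mathrm{Im}\,\omega$ is odd and that $n^d\chi\,\mathrm{Re}\,\omega(p)=E_\nu\Gamma(\ms e_p,\ms e_{-p})$. Similarly, computing $\langle[u]_p,L\ms e_p\rangle$ gives, for $u\in\mc C$,
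\begin{equation}\label{lin}
[(L^*u)_1]_p=\big\{-\ii\gamma\chi^{-1}\dd{u,p\cdot w}+O(|p|^2)\big\}\,\ms e_p\,.
\end{equation}
Since $T\ep\gamma=n$, \eqref{crude} and \eqref{one} give
\begin{equation}\label{bare}
T\mc L(\ep\,\ms e_P)\approx-\kappa^{-1}(\mb k\cdot D^0\mb k)\,\ep\,\ms e_P-\ii[\mb k\cdot w]\,.
\end{equation}

For admissible $h$, let $h^s$ be obtained by replacing each monomial $\be_A$ of $h$ by $\be_A^{s,s}$. If $d=2$, the monomials of degree two are deleted instead. In both cases $\mf m_k(h^s)=\mf m_k(h)$ for all $k$. Let $L_\infty$ be the generator with $\gamma=\gamma_\infty$. The next lemma is proved in Section \ref{s6}.

\begin{lemma}\label{fdt2}
Let $h$ be admissible and $\delta>0$. There exist $s\ge1/\delta$, $u\in\mc C$, a null function $f$, and mean-zero cylinder functions $\Phi_j$ not depending on $\eta_0$, $\eta_{e_j}$, such that
\[
h+(L_\infty^*u)_{\ge2}=h^s+\sum_j(\eta_0-\eta_{e_j})\Phi_j+f\,,\quad \|\Phi_j\|_2\le\delta\,,\quad |\dd{u,h}-\mf d(h)|\le\delta\,.
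\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{corr} in regimes (I) and (II)]
In regime (I) take $F_{\mb k}=\ep\,\ms e_P$. As $g_d(n)/\Theta\to0$, (b) follows from \eqref{crude} and \eqref{bare}.

In regime (II) apply Lemma \ref{fdt2} to $h=\mb k\cdot w$, with $\delta^2$ in place of $\delta<1$ and with $u$ odd in $\mb k$. Take $F_{\mb k}=\ep\,\ms e_P-\ii[u]/T$. Property (a) follows from \eqref{c2}. By \eqref{crude}, \eqref{lin} and \eqref{bare},
\[
T\mc LF_{\mb k}\approx-\big\{\mb k\cdot D^0\mb k+\gamma_\infty^2\chi^{-1}\dd{u,h}\big\}\,\ep\,\ms e_P-\ii\big[h+(L^*_\infty u)_{\ge2}\big]\,.
\]
Lemma \ref{repl} gives $|[h^s]-(\mb b\cdot\mb k)[Q]|_*\le Cs^{-1/2}+o(1)$, and \eqref{c2} gives $|[(\eta_0-\eta_{e_j})\Phi_j]|_*\le C\|\Phi_j\|_2+o(1)$. This proves (b) up to $C\delta$.

In both regimes $\nabla_eF_{\mb k}=T^{-1}\Theta^{1/2}\zeta_e$, where $\zeta_e$ is bounded and has bounded range. By \eqref{c2}, the left-hand side of (c) is at most $C(\ep+\Theta^{1/2}/T)N/T=o(N/T)$.
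\end{proof}

\section{The fluctuation-dissipation equation}\label{s6}

In this section $d\ge2$ and $\gamma$ is fixed. Write a function on $\Omega_n$ as $G=\sum_Ag(A)\xi_A$ in the orthonormal basis $\xi_A=\chi^{-|A|/2}\be_A$. Two sets are adjacent if they differ by the jump of one point to a neighboring vacant site. Let $\|dg\|^2$ be the sum of $|g(A)-g(A')|^2$ over adjacent pairs, so that $\mc E(G)=2\|dg\|^2$. For a large fixed cube $\Lambda$, let
\[
\|g\|_c^2=\sum_x\ \sum_{A:\,|A\cap(\Lambda+x)|\ge2}|g(A)|^2\,.
\]

\begin{lemma}\label{trace}
Suppose that $g$ vanishes on sets with more than $k$ points, and let $C\le s\le n/8$. Then
\[
\|g\|_c^2\le C\big\{k\,g_d(s)\,\|dg\|^2+k^2s^{-d}\|g\|^2\big\}\,.
\]
The last term can be omitted if $g$ vanishes on sets of $\ell^1$-diameter at least $s/2$.
\end{lemma}

\begin{proof}
Fix $x$ and a lexicographically positive $z\in\Lambda-\Lambda$. Start the stopped path which defines $\pi_s$ at $x+z$, and apply to $A$ the transpositions of its edges in turn. These maps are bijections, they fix $x$, and they carry $x+z$ to the end of the path. By Minkowski's inequality,
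\[
\|\mb 1_{A\ni x,x+z}\,g\|\le\sum_e\phi_{1,s}(e)\,\|\mb 1_{A\ni x}\nabla_{e+x+z}\,g\|+\sum_y\pi_s(y)\,\|\mb 1_{A\ni x,x+z+y}\,g\|\,.
\]
Apply the Cauchy-Schwarz inequality, square, and sum over $x$ and $z$. Under the last assumption the second sum vanishes.
\end{proof}

Let $\mc X_k$ be the connected graph of $k$-point subsets of $\Z^d$ modulo translations, and $\mc X=\bigcup_{k\ge2}\mc X_k$. Its edges are indexed by pairs $(j,E)$ with $E\cap\{0,e_j\}=\emptyset$, and join $E\cup\{0\}$ to $E\cup\{e_j\}$. Modulo null functions, we identify $f=\sum f(A)\xi_A\in\mc C$ with the finitely supported function $A\mapsto\sum_xf(A+x)$ on $\mc X$. Then $\dd{\cdot,\cdot}$ is the product of $\ell^2(\mc X)$, and $\sum_j(\eta_0-\eta_{e_j})\Phi_j$ is the divergence of the flow $(j,E)\mapsto\sqrt\chi\,\Phi_j(E)$. The operators $L$ and $L^*$ become locally finite matrices, transposes of each other, and $\dd{g,-Lg}$ is comparable to $\|dg\|^2$. Since all Bernoulli measures are invariant, $\mf m_k(Lu)=\mf m_k(L^*u)=0$. Thus $L$ and $L^*$ annihilate the indicator $\mb 1_k$ of the $k$-point sets.

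A finitely supported function on $\mc X$ lifts to a translation invariant function on the subsets of a large torus. This multiplies all the quadratic forms below by $n^d$, so we may use either setting.

Let $\bar x$ be the barycenter of $A$, let $V_0$ be a large constant, and set
\[
V(A)=V_0+\sum_{x\in A}|x-\bar x|^2\,,\qquad \ms r(A)=\max\{|A|,\log V(A)\}\,.
\]

\begin{lemma}\label{sector}
If $g,g':\mc X\to\mathbb R$ vanish on $\{\ms r>M\}$, then $|\dd{g,Lg'}|\le CM\,\|dg\|\,\|dg'\|$.
\end{lemma}

\begin{proof}
Let first $g$, $g'$ be arbitrary functions on the subsets of the torus. For $A,B\subset\Lambda$ let
\[
\ms N(A,B)=\sum_x\sum_Eg\big(E\cup(A+x)\big)\,g'\big(E\cup(B+x)\big)\,,
\]
where $E$ is disjoint from $(A\cup B)+x$. Define $\ms T(A,B)$ in the same way, with $E$ disjoint from $\Lambda+x$. Let $a_B$ be the operator $\xi_E\mapsto\mb 1\{B\subset E\}\xi_{E\setminus B}$. Every operator acting on the sites of $\Lambda$ is a combination of the $a_A^*a_B$. Hence $\langle G,LG'\rangle=\sum l(A,B)\,\ms N(A,B)$, a finite sum over translation classes of pairs. Since $L$ and $L^*$ annihilate the constants and the number of particles, $l(A,B)=0$ if $A$ or $B$ is empty, and
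\begin{equation}\label{cons}
\sum_zl(A,\{z\})=\sum_zl(\{z\},B)=0\,.
\end{equation}

Write $\equiv$ for equality up to a form bounded by
\begin{equation}\label{good}
C\big(\|dg\|\,\|dg'\|+\|dg\|\,\|g'\|_c+\|g\|_c\,\|dg'\|\big)\,.
\end{equation}
Call $\ms T(A,B)$ a contact form if $|A|,|B|\ge2$. For non-empty $A$ and $B$, the difference $\ms N(A,B)-\ms T(A,B)$ is a sum of contact forms. Moving points inside $\Lambda$ shows that $\ms T(A,B)\equiv\ms T(A,B')$ if $|A|\ge2$ and $|B|=|B'|$, and symmetrically. By \eqref{cons}, the terms with $|A|+|B|\ge3$ therefore add up to a combination of contact forms, modulo \eqref{good}.

For singletons, $\ms T(y,z)-\ms T(y,z')-\ms T(y',z)+\ms T(y',z')\equiv0$ and $\ms N(y,z)=\ms N(0,z-y)$. So, modulo contact forms and \eqref{good}, $\ms N(0,z+e_j)-\ms N(0,z)$ equals $\ms N(0,e_j)-\ms N(0,0)$, which in turn equals
\[
\ms M_j=\sum_x\sum_{E\cap\{x,x+e_j\}=\emptyset}g(E\cup\{x\})\,\big\{g'(E\cup\{x+e_j\})-g'(E\cup\{x\})\big\}\,.
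\]
Using \eqref{cons} again, we obtain
\[
\langle G,LG'\rangle\equiv\sum_jt_j\ms M_j+\sum_{a,b\ge2}t_{a,b}\,\ms T_{a,b}\,,
\]
where $\ms T_{a,b}$ is one contact form with $|A|=a$, $|B|=b$, and the coefficients do not depend on $n$. Take $g=\mb 1_a$ and $g'=\mb 1_b$. Then the left-hand side, the $\ms M_j$ and \eqref{good} vanish. Moreover $\ms T_{a,b}>0$, and $\ms T_{a',b'}=0$ unless $a-a'=b-b'\ge0$. By induction all $t_{a,b}$ vanish.

Now let $g$, $g'$ be as in the statement. Their supports consist of sets with at most $M$ points and diameter at most $Ce^{M/2}$. Lemma \ref{trace} gives $\|g\|_c\le CM\|dg\|$, and likewise for $g'$. It remains to bound $\ms M_j$, which we do on $\mc X$.

Order the points of $A$ line by line, along lines parallel to $e_j$, and by decreasing $j$-th coordinate within a line. Let $A_i$ be obtained by moving the first $i$ points by $e_j$. For each $i$, the map $A\mapsto A_{i-1}$ is a bijection onto the sets whose $i$-th point is free to move by $e_j$. Thus $\ms M_j=\sum_A\sum_ig(A_{i-1})\{g'(A_i)-g'(A_{i-1})\}$. Since $A_{|A|}$ is a translate of $A$, the braces add up to zero, and
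\[
\ms M_j=\sum_A\sum_i\{g(A_{i-1})-g(A)\}\{g'(A_i)-g'(A_{i-1})\}\,.
\]
The first difference is a sum of at most $M$ increments $g(A_l)-g(A_{l-1})$. The Cauchy-Schwarz inequality gives $|\ms M_j|\le M\|dg\|\,\|dg'\|$.
\end{proof}

\begin{lemma}\label{hardy}
For every $A\in\mc X$, $\sum_{A'\sim A}|\log V(A')-\log V(A)|^2\le C/V(A)$. If $d(k-1)\ge3$ and $g:\mc X_k\to\mathbb R$ has $\|dg\|<\infty$, there is a number $c_k$ such that $\sum_A(g(A)-c_k)^2/V(A)\le C\|dg\|^2$. The constants $C$ do not depend on $k$.
\end{lemma}

\begin{proof}
Moving $x$ by a unit vector $z$ changes $V$ by $\delta V=2z\cdot(x-\bar x)+1-1/k$. Summing over all $2dk$ moves gives $\sum\delta V=2d(k-1)$ and $\sum(\delta V)^2\le8V+2dk$. The two forbidden moves of a pair of neighbors contribute $-2/k$ to the first sum. So the sum of $\delta V$ over the allowed moves is at least $2d(k-1)$. Since $k\le CV$ and $|\delta V|/V\le3V_0^{-1/2}$, the first assertion follows. Using $\log(1+t)\ge t-\frac35t^2$ for small $t$, we also get, for $d(k-1)\ge3$ and $V_0$ large,
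\[
\sum_{A'\sim A}\{\log V(A')-\log V(A)\}\ge\frac1V\Big\{2d(k-1)-\frac{24}5-\frac{6dk}{5V_0}\Big\}\ge\frac1V\,.
\]
For finitely supported $g$, multiply by $g(A)^2$ and sum by parts. This gives $\sum g^2/V\le C\|dg\|(\sum g^2/V)^{1/2}$, which is the claim with $c_k=0$.

In general, lift $g$ to the graph of ordered $k$-tuples of distinct points modulo translations, in which neighboring points may also be swapped. This graph has bounded degree and is roughly isometric to $\Z^{d(k-1)}$. The absence of non-constant harmonic functions of finite energy is preserved by rough isometries of such graphs \cite{so}, and it holds for the lattice. By the Royden decomposition \cite[Chapter 9]{lp}, $g$ is therefore a constant plus a limit, pointwise and in energy, of finitely supported functions. Symmetrize these and apply Fatou's lemma.
\end{proof}

\begin{lemma}\label{liou}
If $g:\mc X\to\mathbb R$ satisfies $\|dg\|<\infty$ and $Lg=0$, then $dg=0$.
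\end{lemma}

\begin{proof}
Since $L\mb 1_k=0$, we may assume that the numbers $c_k$ of Lemma \ref{hardy} vanish. The matrix $L$ replaces a non-empty subset of a translate of $\Lambda$ by another one. It therefore changes $\ms r$ by a bounded amount, say by at most $R-2$.

For large integers $M$ let $\mc A_M=\{|\ms r-M|\le R\}$. If $d\ge3$ put $g_M=g$. If $d=2$, let $g_M$ be $g$ minus the multiple of $\mb 1_2$ which makes its mean on the annulus $\mc A_M\cap\mc X_2$ zero. Then $Lg_M=0$. Let $E_M$ be the sum of $\sum_{\mc A_M}g_M^2/V$ and of the energy of $g$ on the edges which meet $\mc A_M$. Lemma \ref{hardy} and the Poincar\'e inequality on planar annuli of bounded aspect ratio give $\sum_ME_M<\infty$.

Let $\psi=\min\{1,(M+1-\ms r)_+\}$ and $\psi'=\min\{1,(R-|\ms r-M|)_+\}$. Both have finite support. We have
\[
c\,\|d(\psi g_M)\|^2\le-\dd{\psi g_M,L(\psi g_M)}=\dd{\psi\psi'g_M,\,L\{(1-\psi)\psi'g_M\}}\,.
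\]
The equality uses $Lg_M=0$ and the choice of $R$. By the first assertion of Lemma \ref{hardy}, both functions on the right have energy at most $CE_M$. Lemma \ref{sector} then gives $\|d(\psi g_M)\|^2\le CME_M$. Since $\liminf ME_M=0$ and $d(\psi g_M)\to dg$ pointwise, $dg=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fdt} and Lemma \ref{fdt2}]
Let $\mc Z$ be the space of finitely supported functions with zero sum on each $\mc X_k$. These are the divergences of finitely supported flows. Give $\mc Z$ the seminorm equal to the infimum of the norms of such flows. A bounded linear functional on $\mc Z$ is given by a function $g$ with $\|dg\|<\infty$. If it vanishes on $L^*\mc C\subset\mc Z$, then $Lg=0$, so it vanishes identically by Lemma \ref{liou}. By the Hahn-Banach theorem $L^*\mc C$ is dense in $\mc Z$. As $h-h^s\in\mc Z$, we obtain the decomposition of Lemma \ref{fdt2} for every $s$, with $\|\Phi_j\|_2$ as small as we wish.

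By \eqref{pi} and \eqref{phi}, $\be_A^{s,s}-\be_A^{2s,2s}$ is the divergence of a flow on $\mc X$ of norm at most $Cs^{1-d/2}$, and at most $Cs^{1-d}$ if $|A|\ge3$. Summing over dyadic scales gives $\|h^s\|_{-1}\le Cs^{-1/2}$. Hence $\|h\|_{-1}<\infty$, and a sequence $u_l$ as in Proposition \ref{fdt} is obtained by letting $s\to\infty$ and $\|\Phi_j\|_2\to0$.

Since $\|du\|\le C\|L^*u\|_{-1}$, every such sequence is Cauchy for $\|d\cdot\|$, and any two are equivalent. So $\mf d(h)$ is well defined. It is quadratic because the sequences can be chosen linearly in $h$, and it equals $\lim\dd{u_l,-Lu_l}$. If it vanishes, then $\|du_l\|\to0$. In that case $\dd{h,g}=-\lim\dd{u_l,Lg}=0$ for all $g\in\mc C$, because $Lg\in\mc Z$, so $h$ is null.
\end{proof}

\section{The adjoint generator}\label{s7}

Define a commutative product by $\be_A\dm\be_B=\be_{A\cup B}$ if $A\cap B=\emptyset$, and $\be_A\dm\be_B=0$ otherwise. Frequencies are taken modulo $2\pi$. For a family $p_J=(p_l)_{l\in J}$ put $\Sigma_J=\sum_{l\in J}p_l$.

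\begin{lemma}\label{gen}
There exist numbers $\mf c(p_J)$ and functions $\mf v(p_J)\in\mc C$, supported in a fixed cube, such that
\[
L^*(\ms e_{p_0}\dm\cdots\dm\ms e_{p_k})=\sum_{\emptyset\ne J\subset\{0,\dots,k\}}\big\{\mf c(p_J)\,\ms e_{\Sigma_J}+[\mf v(p_J)]_{\Sigma_J}\big\}\dm\mathop{\Diamond}_{l\notin J}\ms e_{p_l}\,.
\]
They vanish for $|J|>C$, and $|\mf c(p_J)|\le C|\Sigma_J|$, $\|\mf v(p_J)\|_2\le C\max_{l\in J}|p_l|$. For $|J|=1$ they are given by \eqref{one}, and
\begin{equation}\label{two}
\mf c(p,p')=-2\ii\gamma\chi\,\mb b\cdot(p+p')+O\big(|p+p'|(|p|+|p'|)\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mc G=\prod_z(1+\varphi_z\be_z)$, the $\dm$-exponential of $\sum\varphi_z\be_z$. Then
\[
L^*\mc G=\sum_{x,j}(\varphi_{x+e_j}-\varphi_x)\,\tau_xW^-_j\prod_{z\ne x,x+e_j}(1+\varphi_z\be_z)\,.
\]
Let $\Lambda$ contain the supports of the currents. The $\dm$-inverse of $1+\varphi_z\be_z$ is $1-\varphi_z\be_z$. Hence $L^*\mc G=\mc H\dm\mc G$, where
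\[
\mc H=\sum_{x,j}(\varphi_{x+e_j}-\varphi_x)\Big\{\tau_xW_j^-\prod_{\substack{z\in\Lambda+x\\ z\ne x,x+e_j}}(1+\varphi_z\be_z)\Big\}\dm\prod_{z\in\Lambda+x}(1-\varphi_z\be_z)\,.
\]
The part of $\mc H$ of degree zero is $E_\nu L^*\mc G=0$. Consequently
\[
(\mc H)_1=(L^*\mc G)_1=\chi^{-1}\sum_x\be_x\,E_\nu[\mc G\,L\be_x]=\chi^{-1}\sum_{x,j}(\be_{x+e_j}-\be_x)\,E_\nu[\mc G\,\tau_xW^+_j]\,.
\]
Take $\varphi_z=\sum_lt_le^{\ii p_l\cdot z}$ and extract the coefficient of $t_0\cdots t_k$ in $L^*\mc G=\mc H\dm\mc G$. The factor $\varphi_{x+e_j}-\varphi_x$ gives the bound on $\mf v$, and the factor $\be_{x+e_j}-\be_x$ gives the bound on $\mf c$. Finally, \eqref{two} follows from $E_\nu[\mc G\,\be_B]=\chi^{|B|}\prod_{z\in B}\varphi_z$ and $\mf m_2(W^+_j)=\gamma b_j$.
\end{proof}

\section{The corrector in dimension two}\label{s8}

We now consider regime (III). Here $\gamma\ge c(\log n)^{-1/2}$, $c(\log n)^{2/3}\le\Theta\le C\log n$, $\kappa\le C\Theta$ and $N=\kappa\Theta$. Write
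\[
w=\mb b\,w^\parallel+\mb n\,h\,,\qquad w^\parallel=\mb b\cdot w/|\mb b|^2\,,\qquad h=\mb n\cdot w\,,
\]
so that $\mf m_2(w^\parallel)=1$ and $h$ is admissible. Fix $\delta>0$, and let $s$, $u$, $\Phi_j$ be given by Lemma \ref{fdt2}.

\subsection{Definition of the corrector}
Set
\[
\rho=\big\lceil e^{(\log\log n)^4}\big\rceil\,,\qquad \Delta=\log\rho\,,\qquad K=\lceil(\log\log n)^2\rceil\,,
\]
and let $i_*$ be the largest integer with $\rho^{i_*+10}\le n$. Factors such as $K!\,(\log n)^{CK}$ are $\rho^{o(1)}$. By \eqref{c3}, the $L^2$ and $L^{3N}$ norms of polynomials of degree $K+O(1)$ agree up to such a factor.

We identify a kernel $f$ on $\T^2_n$ with the function $\sum_zf(z)\be_z$. We write $f(z)=\int\hat f(p)e^{\ii p\cdot z}dp$, where $\int dp$ is the average over the $n^2$ frequencies. Let $\partial f$ have Fourier transform $\ii p\hat f(p)$.

The discrete version of \eqref{ode} is the recursion
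\[
\varkappa_{-1}=\varkappa_0=1\,,\qquad \varkappa_i=\varkappa_{i-1}+\frac{\vartheta}{\sqrt{\varkappa_{i-2}}}\,,\qquad \vartheta=\frac{\gamma^2\chi\mf b\,\Delta}{2\pi\sqrt{\det D^1}}\,.
\]
Put $\beta_i=(\varkappa_i-1)/\mf b$ and $\mb D_i=D^1+\beta_i\,\mb b\otimes\mb b$. For $1\le i\le i_*$, let $\mc S_i$ be the shell $\{\rho^{-i-1}<|p|_\infty\le\rho^{-i}\}$, and define
\[
\hat Y_i(p)=\frac{\mb 1\{p\in\mc S_i\}}{2\,p\cdot\mb D_{i-2}\,p}\,,\qquad X_i=2\gamma\,\mb b\cdot\partial Y_i\,,\qquad Z_i=2\gamma\,\mb n\cdot\partial Y_i\,.
\]
Then $\|Y_i\|\le C\rho^{i+1}$, $\|\partial Y_i\|^2\le C\,Y_i(0)\le C\Delta$ and $\sup|\partial Y_i|\le C/\rho$.

A \emph{chain} is a possibly empty sequence $\mb i=(i_1,\dots,i_k)$ in $\{1,\dots,i_*\}$, with $i_l\ge i_{l+1}+2$ and length $|\mb i|=k\le K$. There are $\rho^{o(1)}$ chains. For a non-empty chain $\mb i$, we denote by $i$ its last entry and by $\mb i'$ the chain without this entry. Let $X_{\mb i}=X_{i_1}\dm\cdots\dm X_{i_k}$, $X_\emptyset=1$ and $Z_{\mb i}=X_{\mb i'}\dm Z_i$. The corrector is
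\begin{equation}\label{defU}
F_{\mb k}=\ep\,\ms e_P-\frac{\ii\,\mb b\cdot\mb k}T\,U\,,\qquad U=\sum_{\mb i\ne\emptyset}\big\{[X_{\mb i'}\dm Y_i\dm\be_0]+[Z_{\mb i}\dm u]\big\}\,.
\end{equation}
To a product of kernels we attach the weight $\ms w(f_1\dm\cdots\dm f_k)=\prod_l\frac54\chi\|f_l\|^2$.

\begin{lemma}\label{sums}
We have $\varkappa_{i_*}/\kappa\to1$ and $2\gamma^2\chi Y_i(0)=\beta_i-\beta_{i-1}+O(1/\rho)$. Moreover,
\[
\sum_{\mb i}\big(\tfrac{16}{15}\big)^{|\mb i|}\ms w(X_{\mb i})=o(\Theta/\Delta)\,,\qquad \sum_{\mb i\ne\emptyset}\ms w(X_{\mb i'})\,\|\partial Y_i\|^2\le C\Theta\,.
\]
\end{lemma}

\begin{proof}
The increment $\varkappa_i^{3/2}-\varkappa_{i-1}^{3/2}$ lies between $\frac32\vartheta$ and $\frac32\vartheta(\varkappa_i/\varkappa_{i-2})^{1/2}$. The lower bound gives $\varkappa_i/\varkappa_{i-2}\le1+C/i$ for $i\ge4$, and this ratio is always at most $C\Delta$. Hence $\varkappa_{i_*}^{3/2}=1+\frac32\vartheta i_*(1+o(1))$. As $i_*\Delta\sim\log n$, the first assertion follows.

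For $D=\mb D_{i-2}$, a linear change of variables and polar coordinates give
\[
\int_{\mc S_i}\frac{dp}{p\cdot Dp}=\frac\Delta{2\pi\sqrt{\det D}}\,,\qquad \int_{\mc S_i}\frac{(\mb b\cdot p)^2\,dp}{(p\cdot Dp)^2}=\frac{\Delta\;\mb b\cdot D^{-1}\mb b}{4\pi\sqrt{\det D}}\,,
\]
up to a relative error $O(\rho^{-2})$ from the Riemann sums. Here $\det D=\varkappa_{i-2}\det D^1$ and $\mb b\cdot D^{-1}\mb b=\mf b/\varkappa_{i-2}$. This proves the second assertion. With $d_i=\varkappa_i-\varkappa_{i-1}$, it also shows that
\[
\chi\|X_i\|^2=(1+o(1))\,\frac{d_i}{2\varkappa_{i-2}}\,,\qquad \|\partial Y_i\|^2\le C\,\frac{d_i}{\gamma^2}\,.
\]
The $d_i$ decrease, so $d_j/\varkappa_{j-2}\le\log(\varkappa_{j-2}/\varkappa_{j-3})$ for $j\ge3$. Therefore
\[
\prod_{j\ge i+2}\big(1+\tfrac43\chi\|X_j\|^2\big)\le(\varkappa_{i_*}/\varkappa_{i-1})^{3/4}\,,\qquad i\ge1\,.
\]
The first sum is thus at most $C\Delta^2\kappa^{3/4}=o(\Theta/\Delta)$. The second is at most $C\gamma^{-2}\kappa^{3/4}\sum_id_i\varkappa_{i-1}^{-3/4}$. Since $d_1=\vartheta$ and $d_i\le d_{i-1}$, this is at most $C\gamma^{-2}\kappa^{3/4}(\vartheta+\kappa^{1/4})\le C\Theta$.
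\end{proof}

A kernel, or a flow viewed as a pair of kernels, is \emph{regular at scale $r$} if $|\hat f(p)|\le\rho^{o(1)}\min\{r,|p|^{-1}\}$ and if $|\nabla\hat f(p)|\le\rho^{o(1)}r/|p|$ away from the boundaries of the shells. The kernel $\partial Y_i$ is regular at scale $\rho^{i+1}$. For such $f$ and a frequency $q$ with $|q|\le1/r$,
\begin{equation}\label{mod}
\int|\hat f(p+q)-\hat f(p)|^2dp\le\rho^{o(1)}\,r|q|\,.
\end{equation}
To see this, use the first bound within distance $2|q|$ of the origin and of the boundaries, and the second bound elsewhere. Averaging \eqref{mod} over $|q|_\infty\le2\pi\rho/n$ gives
\begin{equation}\label{tail}
\big\|f\,\mb 1\{|z|_\infty>n/\rho\}\big\|\le\rho^{-2}\qquad\text{if } r\le\rho^{i_*+4}\,.
\end{equation}

\subsection{Estimates of remainders}
We call $R$ \emph{negligible} if $|R|_*\le\rho^{-c}$ for a fixed $c>0$ and large $n$. We write $\simeq$ for equality up to such a term. All bounds below are uniform over chains, so negligible terms can be summed over chains.

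For a kernel $f$ of $k$ variables, and with $\sigma$ running over their permutations,
\begin{equation}\label{sym}
\Big\|\sum_{z_1,\dots,z_k}f(z)\,\be_{z_1}\dm\cdots\dm\be_{z_k}\Big\|_2^2\le\frac{\chi^k}{k!}\Big\|\sum_\sigma f\circ\sigma\Big\|^2\le k!\,\|f\|^2\,.
\end{equation}
The functions which occur below are sums of terms
\begin{equation}\label{amp}
R=\int\psi(p_1,\dots,p_k)\;\ms e_{p_1}\dm\cdots\dm\ms e_{p_k}\dm[\be_A]_{p_0}\,dp\,,\qquad p_0=P-\sum_{l\ge1}p_l\,,
\end{equation}
with $k\le K+O(1)$ and $A$ in a fixed cube. We call $\psi$ the amplitude, and write $\|\psi\|$ for its norm in $L^2(dp)$. For example, $[f_1\dm\cdots\dm f_k\dm\be_A]$ has amplitude $\prod\hat f_l(p_l)$.

\begin{lemma}\label{neg}
The term \eqref{amp} is negligible in each of the following cases:
\begin{itemize}
\item[(1)] $|A|\ge2$ and $\|\psi\|\le\rho^{-c}$;
\item[(2)] $|A|=1$ and $\big\|\psi/(n^{-1}+\max_{l\ge0}|p_l|)\big\|\le\rho^{-c}$.
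\end{itemize}
\end{lemma}

\begin{proof}
Let $G=\sum g(B)\xi_B$ have the degree of $R$, with $\mc E(G)+n^{-2}\|G\|_2^2\le1$. Lemma \ref{trace}, applied at scale $\lfloor n/8\rfloor$, gives $\|g\|_c\le\rho^{o(1)}$. The kernel of $R$ has norm $n\|\psi\|$. In case (1) it is supported on tuples with two nearby points, so $|\langle R,G\rangle|\le n\rho^{-c+o(1)}$. In case (2), view $g$ as a symmetric function on $(\T_n^2)^{k+1}$ which vanishes on the diagonals. Its nearest-neighbor Dirichlet sum is at most $\rho^{o(1)}(\|dg\|^2+\|g\|_c^2)$, and Parseval's identity gives the same bound.

Now solve $R=(n^{-2}-\sum_e\nabla_e)\Xi$. The operator preserves the degree. Testing against $\Xi$ gives $\mc E(\Xi)+n^{-2}\|\Xi\|_2^2\le n^2\rho^{-c}$. Take $\theta_e=-\nabla_e\Xi$ and $S=n^{-2}\Xi$, and apply \eqref{c3}.
\end{proof}

The main remainders are small only by a factor $\delta$ or by a power of $\log n$. For them we cannot afford the loss in \eqref{c3}, and we use explicit flows. In the next lemma $\Pi_{\mb i}$ stands either for $X_{\mb i}$ or for $Z_{\mb i}$, and the sums run over any set of chains.

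\begin{lemma}\label{flow}
{\rm(1)} Let $A\neq\emptyset$ be a fixed set. Let $\pi$ be either the constant $1$, with $\|\pi\|=1$, or a probability kernel supported in $\{|z|\le C\rho\}$. Let $\phi_{\mb i}$ be flows of norm $\rho^{o(1)}$ which satisfy the bound \eqref{tail}. Assume that they vanish on the edges which touch $A$ or the support of $\pi$, or that $\sup|\phi_{\mb i}|\le\rho^{-c}$. Then
\[
\Big|\sum_{\mb i}[\Pi_{\mb i}\dm\pi\dm\be_A\dm\dv\phi_{\mb i}]\Big|_*^2\le\frac{C_{|A|}\,\|\pi\|^2}\Theta\sum_{\mb i}\ms w(\Pi_{\mb i})\,\|\phi_{\mb i}\|^2+\rho^{-c'}\,.
\]
{\rm(2)} For a fixed $f\in\mc C$, the bound
\[
\Big|\sum_{\mb i}[\Pi_{\mb i}\dm f]\Big|_*^2\le\frac{\ms C}\Theta\sum_{\mb i}\ms w(\Pi_{\mb i})+\rho^{-c'}
\]
holds with $\ms C=0$ if $f$ is null, with $\ms C=C\|\Phi\|_2^2$ if $f=(\eta_0-\eta_{e_j})\Phi$ and $\Phi$ does not depend on $\eta_0$, $\eta_{e_j}$, with $\ms C=C_g\,r^{-2}$ if $f=g^r$ for an admissible $g$, and with $\ms C=C_f$ if $f$ is admissible.
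\end{lemma}

\begin{proof}
The sum in (1) equals $\sum_e(\be_{e^-}-\be_{e^+})\dm\Xi_e$, where
\[
\Xi_e=\sum_{\mb i}\sum_xe^{\ii P\cdot x}\phi_{\mb i}(e-x)\,\tau_x(\Pi_{\mb i}\dm\pi\dm\be_A)\,.
\]
Let $\Xi^0_e$ be obtained by deleting the monomials which contain a site of $e$, and put $\theta_e=(\eta_{e^-}-\eta_{e^+})\Xi_e^0$. The deleted monomials produce terms which contain $\be_{e^-}\be_{e^+}$. The site of $e$ comes either from a factor of $\Pi_{\mb i}$, whose supremum is $O(1/\rho)$, or from $\pi$ or $A$, in which case the assumption on $\phi_{\mb i}$ applies. These terms are negligible by Lemma \ref{neg}(1).

Since $A\ne\emptyset$, different values of $x$ give disjointly supported kernels. So the kernel of the term of $\Xi_e$ with index $\mb i$ has norm $\|\phi_{\mb i}\|\|\pi\|$ times the product of the norms of the factors of $\Pi_{\mb i}$. It has $k+a$ variables, where $k=|\mb i|$ and $a\le|A|+1$. On the support of its Fourier transform the first $k$ variables lie in $\mc S_{i_1},\dots,\mc S_{i_k}$. Given $k+a$ frequencies, the choice of the last $a$ variables thus determines both the chain and the permutation. At most $(k+a)^a\le C_a(5/4)^k$ of the permuted kernels therefore overlap at any point. Chains of different lengths are orthogonal. By \eqref{sym},
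\[
\|\theta_e\|_2^2\le\|\Xi_e\|_2^2\le C_{|A|}\|\pi\|^2\sum_{\mb i}\ms w(\Pi_{\mb i})\|\phi_{\mb i}\|^2\,.
\]

Truncate all kernels and flows at distance $n/\rho$. By \eqref{tail}, \eqref{sym} and \eqref{c3}, this changes $\theta_e$ by at most $1/\rho$ in $L^{3N}$. The truncated function has range $Cn/\rho$ and $L^{3N}$ norm $\rho^{o(1)}$. By \eqref{c2},
\begin{equation}\label{conc}
\Big\|n^{-2}\sum_e\big(|\theta_e|^2-E_\nu|\theta_e|^2\big)\Big\|_N\le\rho^{-1+o(1)}\,.
\end{equation}
This proves (1).

If $f$ is null, the amplitudes contain a factor $e^{-\ii p_0\cdot z}-1=O(1/\rho)$, and Lemma \ref{neg}(1) applies. If $f=(\eta_0-\eta_{e_j})\Phi$, set the factors of $\Pi_{\mb i}$ to zero on the support of $f$. This changes $\Pi_{\mb i}$ by $\rho^{-1+o(1)}$ in $L^2$, and the sum by a negligible term. The $\dm$-product with $f$ becomes an ordinary product of independent factors, and it changes sign under $\sigma^{(0,e_j)}$. As $\|\sum\Pi_{\mb i}\|_2^2\le\sum\ms w(\Pi_{\mb i})$, we conclude as in \eqref{conc}.

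If $f=g^r$, it is a combination of terms $\be_A^{r,r}$ with $|A|\ge3$. Double the two scales alternately until they are of order $\rho$. A step at scale $r'$ is covered by (1), with $A^\circ$ in place of $A$, $\|\phi\|\le C$ and $\|\pi\|\le C/r'$. The sum of these norms is $O(1/r)$. The final term is negligible by Lemma \ref{neg}, because one average has norm $O(1/\rho)$, the other has Fourier transform bounded by $1$, and $\int(n^{-1}+|p|)^{-2}dp\le C\log n$.

Finally, if $f$ is admissible, then $f-f^1$ is the divergence of a finitely supported flow on $\mc X_2$, and the previous cases apply.
\end{proof}

If $\hat f(0)=0$, the \emph{gradient flow} of $f$ is given by $\hat\phi_j(p)=\hat f(p)(1-e^{\ii p_j})/\sum_l|1-e^{\ii p_l}|^2$. It satisfies
\begin{equation}\label{grad}
\dv\phi=f\,,\qquad \|\phi\|^2\le C\int\frac{|\hat f|^2}{|p|^2}\,dp\,,\qquad \sup|\phi|\le C\|f\|\sqrt{\log n}\,.
\end{equation}

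\subsection{The action of the generator}
We abbreviate $[X_{\mb j}\dm f\dm\be_0]$ to $\{\mb j;\hat f\}$. Let
\[
\mc M_\emptyset=-\ii\gamma^{-1}(\mb b\cdot P)\,\ms e_P\,,\qquad \mc M_{\mb j}=-\{\mb j';\,2(\mb b\cdot p)^2\hat Y_j\}\quad\text{for }\mb j\ne\emptyset\,.
\]

\begin{lemma}\label{act}
For every non-empty chain $\mb i$,
\begin{align*}
\mc L[X_{\mb i'}\dm Y_i\dm\be_0]&\simeq-\{\mb i';\,2(p\cdot D^0_np)\hat Y_i\}+[X_{\mb i}\dm w^\parallel]+[Z_{\mb i}\dm h]+(\beta_i-\beta_{i-1})\mc M_{\mb i'}\,,\\
\mc L[Z_{\mb i}\dm u]&\simeq[Z_{\mb i}\dm(L^*u)_{\ge2}]-\{\mb i';\,2\gamma^2\chi^{-1}(\mb n\cdot p)\dd{u,p\cdot w}\,\hat Y_i\}\,.
\end{align*}
\end{lemma}

\begin{proof}
The first function has amplitude $\psi=\hat Y_i(p_k)\prod_{l<k}\hat X_{i_l}(p_l)$, where $k=|\mb i|$. We have $\|\psi\|\le\rho^{i+1+o(1)}$ and $\|\,|p_k|\psi\|\le\rho^{o(1)}$. Put $q=p_0+p_k=P-\sum_{1\le l<k}p_l$. On the support of $\psi$,
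\[
|q|+\sum_{1\le l<k}|p_l|\le C\rho^{-i-2}\le C|p_k|/\rho\,,\qquad |p_k|\le C/\rho\,.
\]
We go through the terms of Lemma \ref{gen}.

\emph{The terms $\mf c$ with $|J|=1$.} Together with $\ii\gamma\,\mb q\cdot P$, they multiply $\psi$ by
\[
\ii\gamma\,\mb q\cdot P-\sum_{l\ge0}\omega(p_l)=-2\,p_k\cdot D^0_np_k+O(|p_k|^2/\rho)\,.
\]
This gives the first term, with an error covered by Lemma \ref{neg}(2).

\emph{The terms $\mf v$ with $|J|=1$.} By Lemma \ref{neg}(1) we may discard $J=\{l\}$ for $1\le l<k$, as well as the error in \eqref{one}. For $J=\{0\}$, the factor $-\ii\gamma\,p_0\cdot w$ may be replaced by $\ii\gamma\,p_k\cdot w$. The result is $\gamma\sum_a[X_{\mb i'}\dm\partial_aY_i\dm w_a]$. For $J=\{k\}$, use $p_0$ as a variable in place of $p_k$. As $\hat Y_i$ is even, $-\ii p_k\hat Y_i(p_k)=\widehat{\partial Y_i}(p_0-q)$. By \eqref{mod} the shift $q$ may be dropped, and we obtain the same result again. The sum of the two is $[X_{\mb i}\dm w^\parallel]+[Z_{\mb i}\dm h]$.

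\emph{The sets $J$ with $|J|\ge2$ which contain some $1\le l<k$.} The new amplitude is obtained by integrating over $(p_{l'})_{l'\in J}$ with $\Sigma_J$ fixed. The variable $p_l$ ranges over a set of measure $O(\rho^{-2i-4})$. By the Cauchy-Schwarz inequality, the integral of $|\psi|$ has norm at most $C\rho^{-i-2}\|\psi\|\le\rho^{-1+o(1)}$. The term $\mf v$ is negligible by Lemma \ref{neg}(1). The term $\mf c$ is negligible by Lemma \ref{neg}(2), since $|\mf c|\le C|\Sigma_J|$.

\emph{The set $J=\{0,k\}$.} We integrate over $p_k$. As $\int|p|\hat Y_i\,dp\le C/\rho$, the term $\mf v$ and the error in \eqref{two} are negligible. What remains is $[X_{\mb i'}\dm\be_0]$ with its amplitude multiplied by $-2\ii\gamma\chi Y_i(0)\,\mb b\cdot q$. By Lemma \ref{sums} this factor may be replaced by $-\ii\gamma^{-1}(\beta_i-\beta_{i-1})\,\mb b\cdot q$. If $k=1$, then $q=P$. If $k\ge2$, then $q=-p_{k-1}+O(|p_{k-1}|/\rho)$, and $\ii\gamma^{-1}(\mb b\cdot p)\hat X_j=-2(\mb b\cdot p)^2\hat Y_j$. In both cases we obtain $(\beta_i-\beta_{i-1})\mc M_{\mb i'}$.

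For the second formula, expand also the monomials of $u$ in plane waves. The sets $J$ which involve only variables of $u$ give $[Z_{\mb i}\dm L^*u]$. Its part $[Z_{\mb i}\dm(L^*u)_1]$ is computed from \eqref{lin}, with $p_0=-p_k+O(|p_k|/\rho)$ and Lemma \ref{neg}(2). If $J$ is a single variable of $Z_{\mb i}$, the amplitude gains a factor $O(1/\rho)$ and the monomial of $u$ remains, so Lemma \ref{neg}(1) applies. The same holds for the term $\ii\gamma\,\mb q\cdot P$. In all other cases a variable of $Z_{\mb i}$ is integrated over a set of measure $O(\rho^{-2})$. The amplitude had norm $\rho^{o(1)}$, so these terms are negligible as in the third step.
\end{proof}

\subsection{Proof of Proposition \ref{corr} in regime (III)}
We begin with (b). Let
\[
\mc D(p)=p\cdot(D^0_n-D^1)p+\gamma^2\chi^{-1}(\mb n\cdot p)\dd{u,p\cdot w}\,.
\]
By the definition of $D^1$ and Lemma \ref{fdt2}, for large $n$,
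\begin{equation}\label{mis}
|\mc D(p)|\le C\delta|p|^2+C_u\gamma^2|\mb b\cdot p|\,|p|\,.
\end{equation}
Give the empty chain the last entry $j=i_*+2$. A chain $\mb j$ of length less than $K$ is extended by the entries $i\le j-2$. When we sum Lemma \ref{act} over chains, the total coefficient of $\mc M_{\mb j}$ is therefore $\beta_{j-2}$. Since $2(p\cdot\mb D_{j-2}p)\hat Y_j$ is the indicator of $\mc S_j$, we obtain
\begin{equation}\label{tel}
[w^\parallel]+\mc LU\simeq\beta_{i_*}\mc M_\emptyset+R_1+R_2+R_3\,,
\end{equation}
where
\begin{gather*}
R_1=\sum_{\mb j}\big([X_{\mb j}\dm w^\parallel]-\{\mb j;\hat f_{\mb j}\}\big)\,,\\
R_2=\sum_{\mb i\ne\emptyset}\big[Z_{\mb i}\dm\big(h+(L^*u)_{\ge2}\big)\big]\,,\qquad R_3=-\sum_{\mb i\neq\emptyset}\{\mb i';\,2\mc D\hat Y_i\}\,.
\end{gather*}
Here $\hat f_{\mb j}$ is the indicator of $\mc S_1\cup\dots\cup\mc S_{j-2}$ if $|\mb j|\le K-2$. It is $\sum_{i\le j-2}2(p\cdot D^1p)\hat Y_i$ if $|\mb j|=K-1$, and zero if $|\mb j|=K$.

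\emph{The term $R_2$.} Lemma \ref{sums} gives $\sum\ms w(Z_{\mb i})\le C\Theta$. The function $(L^*u-L^*_\infty u)_{\ge2}$ is $\gamma-\gamma_\infty$ times a fixed admissible function. Lemmata \ref{fdt2} and \ref{flow}(2) thus give $|R_2|_*\le C\delta+o(1)$.

\emph{The term $R_3$.} Group the terms with the same $\mb i'$. Apply Lemma \ref{flow}(1) to the gradient flow of the kernel with Fourier transform $\sum_i2\mc D\hat Y_i$. This flow is regular at scale $\rho^{i_*+1}$. By \eqref{grad} and \eqref{mis}, its supremum is at most $\rho^{-1+o(1)}$ and its squared norm is at most $\sum_i(C\delta^2\|\partial Y_i\|^2+C_u\|X_i\|^2)$. Lemma \ref{sums} gives $|R_3|_*\le C\delta+o(1)$.

\emph{The term $R_1$.} Put $\pi'_r=\pi_r(\cdot-e_1)$. The function $w^\parallel-\be_0\be_{e_1}$ is admissible. Moreover, $\delta_{e_1}-\pi'_\rho$ is the divergence of a flow which avoids the origin and has squared norm $O(\Delta)$. By Lemmata \ref{sums} and \ref{flow}, we may therefore replace $w^\parallel$ by $\pi'_\rho\dm\be_0$. Consider the kernel
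\[
g_{\mb j}=\pi'_\rho-f_{\mb j}-\pi'_{r}\,,\qquad r=\rho^{j+2}\,.
\]
It has mean zero and norm $O(1/\rho)$, and its gradient flow $\phi_{\mb j}$ is regular at scale $r$. Since $\hat g_{\mb j}$ is bounded, $\|\phi_{\mb j}\|^2\le C\log n$. For every $a$,
\[
\int\big|\hat\pi'_a(p)-\mb 1\{|p|_\infty\le1/a\}\big|^2\,\frac{dp}{|p|^2}\le C\,,
\]
because $|\hat\pi_a'-1|\le Ca|p|$ and $\|\pi'_a\|\le C/a$. If $|\mb j|\le K-2$, then $\hat g_{\mb j}$ is, up to two such errors, the indicator of at most three shells. Hence $\|\phi_{\mb j}\|^2\le C\Delta$ for these chains. As $(16/15)^{K-1}\ge\log n$ for large $n$, in all cases $\|\phi_{\mb j}\|^2\le C\Delta(16/15)^{|\mb j|}$. Lemmata \ref{sums} and \ref{flow}(1) give $\sum_{\mb j}\{\mb j;\hat g_{\mb j}\}\approx0$.

We are left with the terms $\{\mb j;\hat\pi'_r\}$. If $\mb j\ne\emptyset$, the amplitude has norm at most $\rho^{-j-2+o(1)}$ and one frequency is at least $\rho^{-j-1}$, so the term is negligible by Lemma \ref{neg}(2). If $\mb j=\emptyset$, the term is $[\be_A^{r,1}]$ with $A=\{0,e_1\}$ and $r=\rho^{i_*+4}\le\ell$. Since $\log(2\ell/r)\le C\Delta=o(\Theta)$, Lemma \ref{repl} shows that $R_1\approx[Q]$.

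Lemma \ref{flow}(2), for the empty chain, gives $[h]\approx0$. We insert these estimates and \eqref{tel} in \eqref{bare} and \eqref{defU}. Up to $C\delta+o(1)$ in $|\cdot|_*$, the function $T\mc LF_{\mb k}$ equals
\[
-\kappa^{-1}\big\{\mb k\cdot D^0\mb k+\beta_{i_*}(\mb b\cdot\mb k)^2\big\}\,\ep\,\ms e_P-\ii(\mb b\cdot\mb k)[Q]\,.
\]
Either $\gamma_\infty=0$ and $D^1=D^0$, or $\kappa\to\infty$. Since $\varkappa_{i_*}/\kappa\to1$, the coefficient of $-\ep\,\ms e_P$ converges to $\mb k\cdot\mb A\mb k$. This proves (b).

By \eqref{sym} and \eqref{c3}, $\|U\|_N\le n\rho^{i_*+1+o(1)}\le T\rho^{-8}$. This proves (a).

It remains to prove (c). For $e=(x,x+e_a)$,
\[
\nabla_e\big(\mathop{\Diamond}_l\ms e_{p_l}\big)=(\eta_{e^-}-\eta_{e^+})\sum_le^{\ii p_l\cdot x}(e^{\ii p_l\cdot e_a}-1)\,\Big(\mathop{\Diamond}_{l'\ne l}\ms e_{p_{l'}}\Big)^0\,,
\]
where the superscript deletes the monomials which contain a site of $e$. Apply this to $[X_{\mb i'}\dm Y_i\dm\be_0]$, with the bounds from the proof of Lemma \ref{act}. Up to $\rho^{-1+o(1)}$ in $L^2$, only $l=k$ and $l=0$ contribute. Before the deletion, they give
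\[
\sum_ze^{\ii P\cdot z}\,\partial_aY_i(x-z)\,\tau_z(X_{\mb i'}\dm\be_0)-e^{\ii P\cdot x}\,\tau_x(X_{\mb i'}\dm\partial_aY_i)\,.
\]
For $[Z_{\mb i}\dm u]$, with the same error, only the variables of $u$ contribute. They give a bounded number of terms $\tau_z(Z_{\mb i}\dm\be_B)$ with $|z-x|\le C_u$. All the kernels in these expressions have norm $\rho^{o(1)}$ and satisfy \eqref{tail}.

Hence $\nabla_eF_{\mb k}=T^{-1}\Theta^{1/2}\zeta_e$, where $\|\zeta_e\|_{3N}\le\rho^{o(1)}$ and $\zeta_e$ is within $\rho^{-1+o(1)}$ in $L^{3N}$ of a function of range $Cn/\rho$. As in \eqref{conc}, the left-hand side of (c) is at most $\rho^{o(1)}(\rho^{-1}+\Theta^{1/2}/T)\,N/T=o(N/T)$. \qed

\end{document}
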